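\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\M}{\mathsf M}
\newcommand{\bg}{\mathbf g}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}

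\title[Timelike minimal surfaces at the critical exponent]{On global regularity for the timelike minimal surface equation at the critical Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove small data global regularity for the timelike minimal surface equation at the scale invariant Sobolev exponent $\frac d2+1$, in every space dimension $d\ge4$ and every co-dimension, without symmetry. The initial slice is assumed to be maximal or, more generally, to have mean curvature which is small in a scale invariant Besov norm. The surface need not be a graph. The best previous result in these dimensions, due to Moschidis and Rodnianski, is local in time and lies $1/6$ of a derivative above scaling. That gap comes from the loss in the Strichartz estimates on rough backgrounds, and our proof uses no such estimates. They are replaced by a two-particle Morawetz inequality, in which the derivatives of the metric only have to be integrable against the energy densities of the two waves. In a Coulomb gauge for the moving frame, the Gauss and Ricci equations return exactly this integrability.
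\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Y:I\times\R^d\to\R^{1+n}$, $n>d$, be a timelike immersion into Minkowski space $(\R^{1+n},m)$, with induced metric $g$ and second fundamental form $k$. We study the Cauchy problem for the minimal surface equation
\begin{equation}\label{eq:min}
\tr_g k=0.
\end{equation}
When the surface is the graph of a map $\phi$, this is a quasilinear wave system $g^{\alpha\gamma}(\partial\phi)\partial_\alpha\partial_\gamma\phi=0$. Dilations of $\R^{1+n}$ preserve \eqref{eq:min}, and they preserve the $\dot H^{\frac d2+1}$ norm of $\phi$ and the $\dot H^{\frac d2-1}$ norm of $k$. The basic question of the low regularity theory is whether a norm at this level controls the solution.

The energy method \cite{HKM} gives local solutions for data more than one derivative above scaling. Strichartz estimates for rough metrics \cite{BC1,Ta2} and the work \cite{ST2} reduce this gap to $\frac12$ for general equations in dimensions $3\le d\le5$. Further progress has to use the structure of the equation. For the Einstein equations such progress was made in \cite{KRS}. For \eqref{eq:min} in co-dimension one, Ai, Ifrim and Tataru \cite{AIT} lowered the gap to $\frac14$ when $d\ge3$. Moschidis and Rodnianski \cite{MR} lowered it to $\frac16$ in every co-dimension. They treat $d=3$ in detail and note that their proof extends to $d\ge4$.

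The number $\frac16$ is the loss in Tataru's $L^2L^\infty$ estimate \cite{Ta2} for metrics with $\partial g\in L^1L^\infty$, and this loss is sharp \cite{ST1}. For this reason, it was suggested in \cite{MR} that the exponent found there might be close to a true threshold.

Global solutions of \eqref{eq:min} are known for small, very regular and decaying data \cite{Br,Li,AAI}. The only result at the critical exponent that we know of is due to Wang and Zhou \cite{WZ}, and concerns radial graphs with $d=2$. The model for a critical theory is the semilinear wave map equation in high dimensions. There, Tataru's theorem in the Besov space $\dot B^{d/2}_{2,1}$ \cite{Ta1} was followed by Tao's theorem in the Sobolev space $\dot H^{d/2}$ \cite{Tao}, and by \cite{KR,SS,NSU}. The Sobolev case is the more delicate one, because the norm no longer keeps the map near a point.

In this paper we prove a quasilinear counterpart of Tao's theorem. Here is an informal statement; the precise one is Theorem \ref{thm:main}.

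\begin{theorem}\label{thm:intro}
Let $d\ge4$ and $n>d$. Consider smooth, asymptotically flat data for \eqref{eq:min} whose curvature is small in $\dot H^{\frac d2-1}$. Assume that the mean curvature of the initial slice inside the surface vanishes, or is small in $\dot B^{\frac d2-1}_{2,1}$. Then the solution is smooth for all $t\in\R$. In suitable coordinates and frames, $k$ is small in $L^\infty\dot H^{\frac d2-1}\cap L^{d+1}(\R^{1+d})$, and $g$ is uniformly close to the Minkowski metric.
\end{theorem}

The condition on the slice always holds for a surface released from rest. Let us point out three consequences.
\begin{itemize}
\item For $d\ge4$ there is no threshold above scaling for the lifespan or the a priori bounds of small solutions. Smooth data on $\R^d$ which are small in $H^\tau\times H^{\tau-1}$ for some $\tau>\frac d2+1$ give global solutions.
\item No weighted norm or higher norm is required to be small.
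\item The tangent plane may turn through an arbitrary angle, so the surface need not be a graph over any plane. See Remark \ref{rem:spiral}.
\end{itemize}

\subsection{The equation in a moving frame}
We start from the observation in \cite{MR} that the curvatures of the tangent and normal bundles have the form $k\wedge k$. We impose Coulomb conditions on both the connection $\omega$ and the coframe $\theta$. For $\Gamma=(\omega,\nabla\theta)$, this leads schematically to
\[
\Gamma=|D|^{-1}(k\wedge k),\qquad (\partial_t+\mathbf A^j(\theta)\partial_j)k=\Gamma\cdot k .
\]
The first relation is quadratic. Hence square summability of the dyadic pieces of $k$ gives summability of those of $\Gamma$, and $g$ stays bounded even though the Gauss map is not controlled. This is the mechanism of \cite{SS,NSU}, where the argument closes with the endpoint Strichartz estimate for $k$. Here that estimate is unavailable. Related cubic elliptic-hyperbolic models were studied above scaling in \cite{BC2}.

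\subsection{A substitute for the Strichartz estimate}
We never estimate $\Gamma$ in $L^1L^\infty$. The energy estimate for a dyadic piece $k_\lambda$ only needs
\begin{equation}\label{eq:i1}
\iint|\Gamma|\,|k_\lambda|^2\,dxdt\ll\|k_\lambda\|_{L^\infty L^2}^2.
\end{equation}
We show in Section \ref{sec:mor} that \eqref{eq:i1} also suffices for the bound
\begin{equation}\label{eq:i2}
\iiint_{|x-y|\le R}\Big(\frac{|k_\lambda(x)|^2|k_\mu(y)|^2}{(\mu R)^2}+|k_\lambda(x)\wedge k_\mu(y)|^2\Big)dxdydt\les R\,\|k_\lambda\|_{L^\infty L^2}^2\|k_\mu\|_{L^\infty L^2}^2,
\end{equation}
for all $R^{-1}\le\mu\le\lambda$. Conversely, \eqref{eq:i2} implies \eqref{eq:i1}. The high-low part of $k\wedge k$ is handled by the first term in \eqref{eq:i2}. For the high-high part, the triangle inequality for angles lets us move the wedge product onto the wave $k_\lambda$ in \eqref{eq:i1}, and then the second term applies.

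Estimate \eqref{eq:i2} is an interaction Morawetz inequality, an idea introduced for the Schr\"odinger equation in \cite{CKSTT} and put in bilinear form in \cite{PV}. Ifrim and Tataru \cite{IT} used such inequalities for cubic quasilinear Schr\"odinger equations, in a bootstrap where they control their own error terms. We follow this scheme. It has also been used for the skew mean curvature flow at and near critical regularity \cite{SZZ,ZZ}. For the wave equation, physical space proofs of bilinear estimates appear in \cite{KRT,WZ2}, and an interaction Morawetz estimate with variable coefficients appears in \cite{DL}.

\medskip
We close with what is not proved here. The dimensions $d=2,3$ are not covered. Two nearly parallel waves interact like Schr\"odinger particles in the $d-1$ transversal variables, and our positivity argument needs $d-1\ge3$. As in \cite{Tao}, the theorem concerns smooth data, and we make no claim of uniqueness or continuous dependence for rough data. Finally, we do not know whether the condition on the initial slice can be dropped. It keeps the slice from being boosted by an unbounded amount relative to a maximal one, and boosts do not preserve the critical norm.

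\section{Notation and basic relations}

\subsection{The geometry of framed immersions}
A \emph{frame} for $Y$ is a map $e=(e_0,\dots,e_n)$ into $SO(1,n)$ such that $e_0,\dots,e_d$ are tangent to $Y$. Frame indices $a,b,c$ run from $0$ to $d$, and $A$ runs from $d+1$ to $n$. Coordinate indices $i,j,l$ run from $1$ to $d$, and $\alpha$ from $0$ to $d$, with $x^0=t$. Repeated indices are summed, and $\nabla$, $\Delta$ are the flat spatial gradient and Laplacian. We write
\[
dY=\theta^ae_a,\qquad e^{-1}de=\omega+k,
\]
where $\omega$ takes values in $\mathfrak{so}(1,d)\oplus\mathfrak{so}(n-d)$ and $k$ is off-diagonal. Then $g=m_{ab}\theta^a\theta^b$ and $k^A{}_b=k^A_{bc}\theta^c$, with $k^A_{bc}$ symmetric. Equation \eqref{eq:min} reads $m^{bc}k^A_{bc}=0$. The structure equations are
\begin{equation}\label{eq:str}
d\theta+\omega\wedge\theta=0,\qquad d\omega+\omega\wedge\omega+k\wedge k=0,\qquad dk+\omega\wedge k+k\wedge\omega=0.
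\end{equation}
The second contains the Gauss and Ricci equations, and the third is the Codazzi equation. We set
\[
\vartheta^a=\theta^a-dx^a,\qquad \Gamma=(\omega_\alpha,\nabla\theta_\alpha)_{0\le\alpha\le d}.
\]
The symbol $\Phi(\theta)$ stands for any smooth function of the coefficients $\theta^a_\alpha$, defined for small $\vartheta$.

\subsection{The $d+1$ decomposition}
For small $\vartheta$ we have
\[
g=-N^2dt^2+\bar g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),\qquad \partial_t=N\hat n+\beta,
\]
and $\bg=(\bar g,N,\beta)$ has the form $\Phi(\theta)$. By \eqref{eq:str}, $\partial_t\theta_i=\partial_i\theta_0+\omega_i\theta_0-\omega_0\theta_i$. Hence
\begin{equation}\label{eq:dg}
\nabla\bg=\Phi(\theta)\Gamma,\qquad\partial_t\bar g=\Phi(\theta)\Gamma.
\end{equation}
The derivatives $\partial_tN$ and $\partial_t\beta$ will never appear.

Let $\psi$ be one of the one-forms $k^A{}_b$. By the Codazzi equation and \eqref{eq:min}, both $d\psi$ and $\operatorname{div}_g\psi$ have the form $\Phi(\theta)\,\omega\,k$. We associate with $\psi$ the vector
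\[
U=(U^0,U^1,\dots,U^d)=(\psi(\hat n),\psi_1,\dots,\psi_d).
\]
Then $\psi_0=NU^0+\beta^jU^j$, and
\[
N\sqrt{\det\bar g}\,\operatorname{div}_g\psi=-\partial_t\big(\sqrt{\det\bar g}\,U^0\big)+\partial_i\big(\sqrt{\det\bar g}\,(\beta^iU^0+N\bar g^{ij}U^j)\big).
\]
Using \eqref{eq:dg}, we obtain
\begin{equation}\label{eq:U}
\begin{gathered}
(\partial_t-\beta\cdot\nabla)U^0=N\bar g^{ij}\partial_iU^j+\mathcal Z,\qquad
(\partial_t-\beta\cdot\nabla)U^i=N\partial_iU^0+\mathcal Z,\\
\partial_iU^j-\partial_jU^i=\mathcal Z.
\end{gathered}
\end{equation}
Here $\mathcal Z$ denotes sums of terms $\Phi(\theta)\Gamma U'$. The letters $U,U',U''$ always denote any of the finitely many vectors obtained in this way, and estimates for $U$ are meant for all of them. The entries of $k\wedge k$ are sums of two-forms $\psi\wedge\psi'$. Therefore
\begin{equation}\label{eq:wedge}
k\wedge k=\textstyle\sum\Phi(\theta)\,(U\wedge U'),
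\end{equation}
where $U\wedge U'$ is the exterior product of two vectors in $\R^{1+d}$.

\subsection{The initial value problem}
Let $\cH^j$ be the completion of $C_c^\infty(\R^d)$ under $\|\nabla f\|_{H^j}$, and let $\cH=\bigcap_j\cH^j$. Let $Y_0(t,x)=(t,x,0)$.

\begin{definition}
An \emph{initial data set} consists of a spacelike immersion $\bar Y:\R^d\to\R^{1+n}$, a future unit timelike normal $\bar n$, and a map $e:\R^d\to SO(1,n)$ such that $e_0=\bar n$ and $e_1,\dots,e_d$ are tangent to $\bar Y$. We require $\bar Y-Y_0(0,\cdot)\in\cH$ and $e-1\in H^\infty$.

A \emph{regular solution} is a timelike solution $Y$ of \eqref{eq:min}, together with a frame, such that $Y-Y_0\in C^\infty(I;\cH)$ and $e-1\in C^\infty(I;H^\infty)$. It is a \emph{development} of the data if, after a diffeomorphism of $\R^d$, $Y(0,\cdot)=\bar Y$ and $\bar n$ is tangent to $Y$.
\end{definition}

The frame in the data only serves to measure their size, and it may differ from the frame of the development. The second fundamental form of the initial slice inside the surface is $h_{ij}=m(\bar n,\partial_i\partial_j\bar Y)$. The slice is \emph{maximal} if $\tr h=\bar g^{ij}h_{ij}$ vanishes.

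\subsection{Frequency localization and constants}
From now on
\[
d\ge4,\qquad s=\tfrac d2-1,\qquad\dot B^\tau=\dot B^\tau_{2,1}(\R^d).
\]
The letters $\lambda,\mu,\nu,\rho,\sigma$ range over $2^{\mathbb Z}$. We write $f_\lambda=P_\lambda f$ for the Littlewood--Paley piece with spectrum in $\{\lambda/2\le|\xi|\le2\lambda\}$. The multiplier $\tilde P_\lambda$ equals $1$ on this set and is supported in $\{\lambda/4\le|\xi|\le4\lambda\}$. We use the local averages
\[
\M_\lambda f=\chi_\lambda*|f|,\qquad\chi_\lambda(x)=\lambda^d(1+\lambda|x|)^{-10d}.
\]
They satisfy $\M_\lambda\M_\mu f\les\M_{\min(\lambda,\mu)}f$ and $(\M_\lambda f)^2\les\M_\lambda(|f|^2)$. Also $\M_\lambda f(x)\sim\M_\lambda f(y)$ when $|x-y|\le\lambda^{-1}$. If $f$ has spectrum in $|\xi|\les\lambda$, then $|f|+\lambda^{-1}|\nabla f|\les\M_\lambda f$.

In mixed norms $L^pL^q$ the first exponent refers to time. Implicit constants depend only on $d$, $n$ and the number $M$ below, and never on the time interval.

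\section{The main results}

\begin{theorem}[Global regularity]\label{thm:main}
Let $n>d\ge4$ and $M\ge1$. There are $\epsilon,C>0$ with the following property. Let $(\bar Y,\bar n,e)$ be an initial data set whose induced metric satisfies $M^{-1}\delta\le\bar g\le M\delta$, and assume that
\begin{equation}\label{eq:D}
\cD:=\|\nabla\bar g\|_{\dot H^s}+\|e^{-1}\nabla e\|_{\dot H^s}+\|\tr h\|_{\dot B^s}\le\epsilon.
\end{equation}
Then the data have a regular development on $\R\times\R^d$ which satisfies
\begin{equation}\label{eq:main}
\sup_{t\in\R}\Big(\|k\|_{\dot H^s}+\|\omega\|_{\dot B^s}+\|g-m_0\|_{\dot B^{s+1}}\Big)+\|k\|_{L^{d+1}(\R^{1+d})}\le C\cD,
\end{equation}
where $m_0=-dt^2+dx^2$.
\end{theorem}

Since $\dot B^{s+1}\subset L^\infty$, the slices $\{t=\text{const}\}$ are uniformly spacelike Cauchy hypersurfaces. Every norm in the theorem is invariant under dilations and under the Poincar\'e group. For graphs, the statement takes the following form.

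\begin{corollary}\label{cor:graph}
Let $\phi_0,\phi_1\in H^\infty(\R^d;\R^{n-d})$ satisfy $|\nabla\phi_0|\le M$ and $|\phi_1|\le1-M^{-1}$. Consider the graph with initial position $\phi_0$ and initial velocity $\phi_1$. It has a global smooth development if
\[
\|\phi_0\|_{\dot H^{\frac d2+1}}+\|\phi_1\|_{\dot H^{\frac d2}}\le\epsilon(d,n,M)
\]
and one of the following holds: \emph{(a)} $\phi_1=0$; \emph{(b)} the slice is maximal; \emph{(c)} $\|\phi_0\|_{\dot B^{\frac d2+1}}\le\epsilon(d,n,M)$.
\end{corollary}

\begin{proof}
The Gram--Schmidt process gives a frame which is a smooth function of $(\nabla\phi_0,\phi_1)$. So the first two terms in \eqref{eq:D} are small by the Moser estimate. Also $\tr h$ is the product of $\nabla^2\phi_0$ with a smooth function of $(\nabla\phi_0,\phi_1)$, and it vanishes if $\phi_1=0$. In case (c) it is small in $\dot B^s$ by \eqref{A1}.
\end{proof}

\begin{remark}\label{rem:spiral}
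Let $\varphi(r)$ be smooth, equal to $\pi$ for $r\le0$ and to $0$ for $r\ge1$. Obtain $\bar Y(x)$ by rotating $Y_0(0,x)$ through the angle $\varphi(L^{-1}\log|x|)$ in the $(x^1,x^{d+1})$ plane, and let $\bar n=(1,0,\dots,0)$. Then $h=0$. For the Gram--Schmidt frame, $\nabla\bar g$ and $e^{-1}\nabla e$ are supported in $1\le|x|\le\exp L$, and their $j$-th derivatives are $O(L^{-1}|x|^{-1-j})$. Decomposing into dyadic annuli and using \eqref{A4}, we get $\cD\les L^{-1/2}$. So Theorem \ref{thm:main} applies for large $L$. The tangent planes at the origin and at infinity coincide but have opposite orientations. Hence $\bar Y$ is not a graph over any plane.
\end{remark}

\section{The relaxed Coulomb gauge condition}

The balanced gauge of \cite{MR} also controls the second time derivatives of $g$. The system \eqref{eq:U} does not need these, so an elliptic gauge will suffice. We add source terms in order to accommodate the given initial slice.

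\begin{definition}
A framed immersion is in the \emph{relaxed Coulomb gauge} if
\begin{equation}\label{eq:gauge}
\partial_i\theta_i(t)=e^{t^2\Delta}\partial_i\theta_i(0),\qquad\partial_i\omega_i(t)=e^{t^2\Delta}\partial_i\omega_i(0).
\end{equation}
\end{definition}

The condition is empty at $t=0$. Apply $\partial_i$ to the $(i,\alpha)$ components of the first two equations in \eqref{eq:str} and use \eqref{eq:gauge}. This gives
\begin{align}
\omega_\alpha&=\omega_\alpha^\circ-\Delta^{-1}\partial_i(\omega\wedge\omega+k\wedge k)_{i\alpha},&\omega^\circ_\alpha&=\partial_\alpha e^{t^2\Delta}\Delta^{-1}\partial_i\omega_i(0),\label{eq:om}\\
\vartheta_\alpha&=\vartheta_\alpha^\circ-\Delta^{-1}\partial_i(\omega\wedge\theta)_{i\alpha},&\vartheta^\circ_\alpha&=\partial_\alpha e^{t^2\Delta}\Delta^{-1}\partial_i\theta_i(0).\label{eq:th}
\end{align}
The free part $\Gamma^\circ=(\omega^\circ,\nabla\vartheta^\circ)$ satisfies
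\begin{equation}\label{eq:free}
\|\Gamma^\circ_\lambda(t)\|_{L^2}\les(1+\lambda|t|)^{-2}\sum_i\|P_\lambda(\omega_i,\nabla\theta_i)(0)\|_{L^2}.
\end{equation}

\section{Global existence: The continuity argument}

The proof of Theorem \ref{thm:main} has five steps.
\begin{itemize}
\item[\textbf{1.}] We change the frame and the coordinates on the initial slice so that $\omega$ and $\nabla\theta$ are small in $\dot B^s$ (Proposition \ref{prop:init}).
\item[\textbf{2.}] We solve locally in the gauge \eqref{eq:gauge}, starting from any slice on which the critical norms are small (Proposition \ref{prop:loc}).
\item[\textbf{3.}] We prove the interaction estimate for linear half-waves on a rough background (Proposition \ref{prop:mor}).
\item[\textbf{4.}] We close a bootstrap argument for the critical norms, uniformly in time (Proposition \ref{prop:boot}).
\item[\textbf{5.}] We show that higher norms stay finite, so that Step 2 can be repeated (Section \ref{sec:pers}).
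\end{itemize}
Steps 3 and 4 are the heart of the proof. We assume that the data are not flat. We treat $t\ge0$, since negative times are handled in the same way.

\section{Step 1: The gauge on the initial hypersurface}

\begin{proposition}\label{prop:init}
Assume \eqref{eq:D}. After a diffeomorphism of $\R^d$ and a rotation of the frame, we obtain an initial data set with
\begin{equation}\label{eq:init}
\|\vartheta_i\|_{\dot B^{s+1}}+\|\omega_i\|_{\dot B^s}+\|k_i\|_{\dot H^s}\les\cD.
\end{equation}
\end{proposition}

\begin{proof}
In this proof all forms live on $\R^d$, and $a,b\ge1$, since $\theta^0=0$ there. The matrix $(\theta^a_j)$ and its inverse are bounded. With $\bar\Gamma$ the Christoffel symbols of $\bar g$, we have $\partial_i\theta^a_j=\bar\Gamma^l_{ij}\theta^a_l-\omega_i{}^a{}_b\theta^b_j$. So \eqref{A1} gives $\|\nabla\theta\|_{\dot H^s}\les\cD(1+\|\nabla\theta\|_{\dot H^s})$, and thus $\|\nabla\theta\|_{\dot H^s}\les\cD$. By \eqref{eq:str} and \eqref{A2},
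\begin{equation}\label{eq:dom}
\|d\omega\|_{\dot B^{s-1}}\les\cD^2.
\end{equation}

\smallskip\noindent\textbf{The boost part of $\omega$.}
The tensor $h_{ij}=-\omega_i{}^b{}_0\theta^b_j$ is symmetric. By \eqref{eq:dom}, \eqref{A1} and \eqref{A2}, $\partial_lh_{ij}-\partial_ih_{lj}$ is $O(\cD^2)$ in $\dot B^{s-1}$. Lemma \ref{lem:ell} and the hypothesis on $\tr h$ give $\|h\|_{\dot B^s}\les\cD$. Hence $\|\omega^b{}_0\|_{\dot B^s}\les\cD$.

\smallskip\noindent\textbf{The rotation part of $\omega$.}
Let $\omega'$ be the part of $\omega$ in $\mathfrak{so}(d)\oplus\mathfrak{so}(n-d)$. We remove its gradient part one frequency at a time, as in \cite{Tao,StT}. Choose $\lambda_0<\lambda_1$ so that the frequencies of $\omega'$ outside $[\lambda_0,\lambda_1]$ contribute at most $\cD$ to its $\dot B^s$ norm. For $\lambda_0\le\lambda\le\lambda_1$, put
\[
\gamma_\lambda=\lambda^s\|\omega'_\lambda\|_{L^2},\qquad\Lambda_\lambda=\Delta^{-1}\operatorname{div}\omega'_\lambda,\qquad O^\lambda=\exp(-\Lambda_\lambda)\,O^{\lambda/2},\qquad O^{\lambda_0/2}=1.
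\]
The factors are orthogonal matrices, and $|\nabla^j\Lambda_\lambda|\les_j\lambda^j\gamma_\lambda$. Induction on $j$ therefore gives $|\nabla^jO^\lambda|\les_j\lambda^j$. It follows that $\|\nabla^j(O^\lambda-O^{\lambda/2})\|_{L^2}\les_j\lambda^{j-s-1}\gamma_\lambda$. By \eqref{A4}, $O=O^{\lambda_1}$ satisfies $\|O\|_{\dot H^{s+1}}\les\cD$. It also satisfies $O-1\in H^\infty$.

Let $S^\lambda=\sum_{\lambda_0\le\mu\le\lambda}\omega'_\mu$ and $\tilde S^\lambda=(O^\lambda)^{-1}(S^\lambda O^\lambda+dO^\lambda)$. The difference $\tilde S^\lambda-\tilde S^{\lambda/2}$ is the conjugate by $O^{\lambda/2}$ of
\[
(\omega'_\lambda-d\Lambda_\lambda)+\big(\exp(\Lambda_\lambda)S^\lambda\exp(-\Lambda_\lambda)-S^\lambda\big)+\big(\exp(\Lambda_\lambda)\,d\exp(-\Lambda_\lambda)+d\Lambda_\lambda\big).
\]
The first term is the divergence free part of $\omega'_\lambda$, and the others are quadratic. Hence
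\[
\|\nabla^j(\tilde S^\lambda-\tilde S^{\lambda/2})\|_{L^2}\les_j\lambda^{j-s}\Big(\lambda^{s-1}\|d\omega'_\lambda\|_{L^2}+\gamma_\lambda\sum_{\mu\le\lambda}\frac\mu\lambda\gamma_\mu\Big).
\]
The bracket has sum $O(\cD^2)$ over $\lambda$, so $\|\tilde S^{\lambda_1}\|_{\dot B^s}\les\cD^2$ by \eqref{A4}. Conjugation by $O$ is bounded on $\dot B^s$ and $\dot H^s$ by \eqref{A1}. Thus, in the frame $eO$,
\[
\|\omega\|_{\dot B^s}+\|k\|_{\dot H^s}+\|\nabla\theta\|_{\dot H^s}\les\cD.
\]

\smallskip\noindent\textbf{The coordinates.}
By the Lax--Milgram theorem and elliptic regularity, the equation $\Delta_{\bar g}y^a=\operatorname{div}_{\bar g}\theta^a$ has a solution with $y^a-x^a\in\cH$. Write $\theta^a-dy^a=J^a_b\theta^b$, where $J\in H^\infty$. This one-form is divergence free, and its differential is $-\omega^a{}_b\wedge\theta^b$. Its covariant derivative is $T_{ij}=\theta^b_j\partial_iJ^a_b$, up to terms of the form $J\omega\theta$.

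By \eqref{A1}, the antisymmetric part and the $\bar g$-trace of $T$ are therefore $O(\cD(1+\|J\|_{\dot B^{s+1}}))$ in $\dot B^s$. Moreover, $\partial_lT_{ij}-\partial_iT_{lj}$ has the form $\nabla\theta\,\nabla J$, to which \eqref{A2} applies. Lemma \ref{lem:ell} gives $\|J\|_{\dot B^{s+1}}\les\cD(1+\|J\|_{\dot B^{s+1}})$, and so $\|J\|_{\dot B^{s+1}}\les\cD$.

Since $dy=(1-J)\theta$ and $y-x$ is bounded, $y$ is a bi-Lipschitz diffeomorphism of $\R^d$. Its Jacobian matrix and the inverse of that matrix are bounded in $L^\infty\cap\dot H^{d/2}$. By the chain rule, \eqref{A1} and induction, composition with $y^{-1}$ is bounded on $\dot H^j$ for integers $0\le j\le d/2$. By interpolation it is bounded on $\dot H^s$ and $\dot B^s$. By the chain rule it is then bounded on $\dot B^{s+1}$. Since $\theta=(1-J)^{-1}dy$, the bound \eqref{eq:init} holds in the coordinates $y$.
\end{proof}

From now on the data satisfy \eqref{eq:init}. They fix the right hand sides in \eqref{eq:gauge}.

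\section{Step 2: Local existence in the relaxed Coulomb gauge}

A \emph{small slice at time $t_0$} is a pair $(Y,e)$ defined on $\R^d$, with $Y-Y_0(t_0,\cdot)\in\cH$, $e-1\in H^\infty$ and $\partial_iY=\theta^a_ie_a$, which satisfies \eqref{eq:gauge} at $t_0$ and
\[
\epsilon_1:=\|\vartheta_i\|_{\dot B^{s+1}}+\|\omega_i\|_{\dot B^s}+\|k_i\|_{\dot H^s}\ll1.
\]
Here the smallness depends only on $d$ and $n$. On such a slice, symmetry and the trace condition determine all the $k^A_{bc}$ linearly from the $k_i$, with coefficients that are smooth functions of the $\theta_i$.

\begin{proposition}\label{prop:loc}
A small slice extends to a regular solution satisfying \eqref{eq:gauge} for $t$ near $t_0$. At $t_0$, all time derivatives of such a solution are determined by the slice, and
\begin{equation}\label{eq:zero}
\|\vartheta_0\|_{\dot B^{s+1}}+\|\omega_0\|_{\dot B^s}\les\epsilon_1+\cD.
\end{equation}
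\end{proposition}

\begin{proof}
Let $\hat n$ be the future unit normal to the slice in the span of $e_0,\dots,e_d$. By \cite{HKM}, the system $g^{\alpha\gamma}(\partial\tilde Y)\partial_\alpha\partial_\gamma\tilde Y=0$ with data $(Y,\hat n)$ at $t_0$ has a local solution with $\partial(\tilde Y-Y_0)\in C^\infty_tH^\infty$. The normal component of this system is \eqref{eq:min}. Extend $e$ to a frame $\tilde e$ for $\tilde Y$ by the Gram--Schmidt process. We look for the solution in the form
\[
Y=\tilde Y\circ\Psi,\qquad e=(\tilde e\circ\Psi)\exp\Lambda',\qquad\Psi(t,x)=(t,x)+Z(t,x),
\]
where $\Lambda'$ takes values in $\mathfrak{so}(1,d)\oplus\mathfrak{so}(n-d)$.

Fix a large integer $j$. If $e-1\in H^j$, then $e^{-1}\nabla e\in\dot H^{-1}\cap H^{j-1}$, because $L^1\cap L^2\subset\dot H^{-1}$. After we apply $\Delta^{-1}$, the conditions \eqref{eq:gauge} thus become an equation $\mathcal F(t,Z,\Lambda')=0$ at each time. Here $\mathcal F$ is a smooth map from a neighbourhood of $(t_0,0,0)$ in $\R\times\cH^j\times H^j$ to $\cH^j\times H^j$, and it vanishes at that point.

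By \eqref{eq:str}, the derivative of $\mathcal F$ there, expressed in the variables $\zeta=\tilde\theta(Z)$ and $\Lambda=\Lambda'+\tilde\omega(Z)$, is
\[
\mathcal T(\zeta,\Lambda)=\Big(\zeta+\Delta^{-1}\partial_i(\omega_i\zeta-\Lambda\theta_i),\ \ \Lambda+\Delta^{-1}\partial_i\big([\omega_i,\Lambda]+[k_i,\zeta^ak(e_a)]\big)\Big).
\]
Since $\dot H^s\subset L^d$, the H\"older and Sobolev inequalities give
\[
\|\omega_i\zeta\|_{L^2}+\|k\,k\,\zeta\|_{\dot H^{-1}}\les\epsilon_1\|\zeta\|_{\dot H^1},\qquad\|\omega_i\Lambda\|_{\dot H^{-1}}\les\epsilon_1\|\Lambda\|_{L^2}.
\]
On $\cH^0\times L^2$, the operator $\mathcal T$ is therefore a small perturbation of a triangular operator with identity diagonal, and it is invertible. If the right hand side is smoother, the second equation improves the regularity of $\Lambda$ and then the first improves that of $\zeta$. So $\mathcal T$ is invertible on every $\cH^j\times H^j$.

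The implicit function theorem now gives $(Z,\Lambda')$ for $t$ near $t_0$. The equations express $\Delta Z$ and $\Delta\Lambda'$ as smooth functions of $t$, $x$, $Z$, $\Lambda'$, $\nabla Z$ and $\nabla\Lambda'$. Elliptic regularity, applied to them and to their time derivatives, shows that $(Z,\Lambda')\in C^\infty_t(\cH\times H^\infty)$ on the same interval.

The equations \eqref{eq:om} and \eqref{eq:th} hold for the pulled back forms, and $k_0=\theta_0^ak(e_a)$. Taking $\alpha=0$ and using \eqref{eq:free}, \eqref{A1} and \eqref{A2}, we find at $t_0$ that
\begin{align*}
\|\omega_0\|_{\dot B^s}&\les\cD+\epsilon_1\|\omega_0\|_{\dot B^s}+\epsilon_1^2(1+\|\vartheta_0\|_{\dot B^{s+1}}),\\
\|\vartheta_0\|_{\dot B^{s+1}}&\les\cD+\|\omega_0\|_{\dot B^s}+\epsilon_1(1+\|\vartheta_0\|_{\dot B^{s+1}}).
\end{align*}
This proves \eqref{eq:zero}. In particular, $Y$ is a timelike immersion near $t_0$.

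Finally, the same two equations express $\mathcal T(\vartheta_0,\omega_0)$ in terms of $t$ and the slice. Since
\begin{equation}\label{eq:ode}
\partial_tY=\theta_0^ae_a,\qquad\partial_te=e(\omega_0+k_0),
\end{equation}
the derivative $\partial_t(Y,e)$ is a smooth function of $(t,Y,e)$, with the loss of one space derivative. This determines all time derivatives.
\end{proof}

\section{Step 3: The interaction estimate}\label{sec:mor}

This section is linear and does not use \eqref{eq:min}. Let $\bg=(\bar g,N,\beta)$ be smooth on $I\times\R^d$, where $I=[0,T]$, with bounded derivatives. Assume that $|\bg-(\delta,1,0)|\le\epsilon_0$ for a small $\epsilon_0=\epsilon_0(d)$. Let $W\ge0$ be a function such that, at each time,
\begin{equation}\label{eq:W}
|\nabla\bg|+|\partial_t\bar g|\le W,\qquad|\bg(x)-\bg(y)|\le|x-y|\,(W(x)+W(y)).
\end{equation}
For a symbol $b(\bg,\xi)$, we write $\Op(b)u(x)=b(\bg(x),D)u(x)$. Set
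\[
H=N|\xi|_{\bar g}-\beta\cdot\xi,\qquad\mathbf n=(1,-\xi/|\xi|_{\bar g}),\qquad|\xi|^2_{\bar g}=\bar g^{ij}\xi_i\xi_j.
\]
A \emph{wave of frequency $\lambda$} is a function $u\in C^1(I;L^2)$ with spectrum in $\{\lambda/4\le|\xi|\le4\lambda\}$. For such a function we put
\[
f=(\partial_t+i\Op(H))u,\qquad\cE[u]=\|u(0)\|_{L^2}^2+\int_I\!\int\big(W\,\M_\lambda u+|f|\big)\,\M_\lambda u\,dxdt.
\]

\begin{proposition}\label{prop:mor}
Let $d\ge4$, and let $u,v$ be waves of frequencies $\lambda\ge\mu$. Put $\mathcal U=\re\Op(\mathbf n)u$ and $\mathcal V=\re\Op(\mathbf n)v$. Then $\|u\|^2_{L^\infty L^2}\les\cE[u]$, and for all $R\ge\mu^{-1}$,
\begin{equation}\label{eq:mor}
\int_I\iint_{|x-y|\le R}\Big(\frac{|\mathcal U(x)|^2|\mathcal V(y)|^2}{(\mu R)^2}+|\mathcal U(x)\wedge\mathcal V(y)|^2\Big)dxdydt\les R\,\cE[u]\cE[v].
\end{equation}
\end{proposition}

We first record how coefficients are frozen. Symbols acting on a wave are always cut off smoothly outside a neighbourhood of its spectrum. Let $b,b'$ be smooth functions of $(\bg,\xi/\lambda)$, supported in $|\xi|\sim\lambda$. By \eqref{eq:W},
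\[
|\Op(b)u(x')-b(\bg(x),D)u(x')|\les|x-x'|\,(W(x)+W(x'))\,\M_\lambda u(x').
\]
If we integrate this against a Schwartz kernel in $x-x'$ at scale $\lambda^{-1}$, the result is
\begin{equation}\label{eq:freeze}
\les\lambda^{-1}\big(W\,\M_\lambda u+\M_\lambda(W\,\M_\lambda u)\big)(x).
\end{equation}
In particular, $\Op(b')\Op(b)u-\Op(b'b)u$ obeys the bound \eqref{eq:freeze}.

\begin{proof}
We have
\[
H(\bg,\xi)-H(\bg,\xi')=(\xi-\xi')\cdot V(\bg,\xi,\xi'),\qquad V=N\frac{\bar g^{-1}(\xi+\xi')}{|\xi|_{\bar g}+|\xi'|_{\bar g}}-\beta.
\]
Write $\frac d{dt}\|u\|_{L^2}^2$ in terms of $\hat u(\xi)\overline{\hat u(\xi')}$, and remove the factor $\xi-\xi'$ by integrating by parts in $x$. The derivative falls on $\bg(x)$. This gives $|\frac d{dt}\|u\|_{L^2}^2|\les\int W(\M_\lambda u)^2+|f||u|$, which proves the energy bound.

For \eqref{eq:mor}, we rescale so that $\mu=1$. Write
\[
\cE=\cE[u]\cE[v],\qquad F(x,y)=u(x)v(y),\qquad z=x-y.
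\]
Let $\Xi=(\xi,\eta)$ be dual to $(x,y)$, and let $\M$ act as $\M_\lambda$ in $x$ and as $\M_1$ in $y$. We use the constant coefficient null symbol
\[
q(\Xi)=\frac\xi{|\xi|}-\frac\eta{|\eta|},
\]
and we write $qF$ for $q(D)F$. By the fundamental theorem of calculus, a smooth symbol which vanishes on $\{q=0\}$ is a combination of the components of $q$ with smooth coefficients. For a large constant $R_0$, define
\[
\cX=\sup_{R\ge R_0}\int_I\iint_{|z|\le R}\big(R^{-1}|qF|^2+R^{-3}|F|^2\big)\,dxdydt.
\]
This is finite because $I$ is bounded. The main task is to prove $\cX\les\cE$.

\smallskip\noindent\textbf{A calculus of quadratic forms.}
Fix $R\ge R_0$ and let $r=(R^2+|z|^2)^{1/2}$. We denote by $O_j$ any symbol $p(\bg,z,\Xi,\Xi')$ with $|\partial_z^\gamma p|\les_\gamma r^{-j-|\gamma|}$, such that the same bounds hold for all derivatives in $\bg$, $\xi/\lambda$, $\xi'/\lambda$, $\eta$ and $\eta'$. Define
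\[
\cB[p]=(2\pi)^{-4d}\iint\!\!\iint p(\bg(t,y),x-y,\Xi,\Xi')\,\hat F(\Xi)\overline{\hat F(\Xi')}\,e^{i(x,y)\cdot(\Xi-\Xi')}\,d\Xi d\Xi'\,dxdy.
\]
The kernel of $p$ is a Schwartz function at scale $\lambda^{-1}$ in the arguments of $u$, and at scale $1$ in those of $v$. So
\[
|\cB[O_j]|\les\iint r^{-j}(\M F)^2,\qquad|\cB[q\,O_j]|\les\iint r^{-j}\,\M(qF)\,\M F,
\]
where $q$ may be evaluated at $\Xi$ or at $\Xi'$. For $0\le j\le4$, the operator $\M$ is bounded on $L^2(r^{-j}dxdy)$, uniformly in $R$. Summing over dyadic values of $r$, we find $\int_I\iint r^{-2}|qF|^2+r^{-4}|F|^2\les R^{-1}\cX$. Consequently
\begin{equation}\label{eq:low}
\int_I\big(|\cB[O_4]|+|\cB[q\,O_3]|\big)dt\les R^{-1}\cX.
\end{equation}

Write $p\approx p'$ if $|\int_I\cB[p-p']dt|\les\cE$. By the energy bound,
\begin{equation}\label{eq:err}
\sup_I\iint(\M F)^2+\int_I\iint(W(x)+W(y))(\M F)^2\les\cE.
\end{equation}
For $p=O_0$, integration by parts in $x$ or in $y$ gives
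\begin{equation}\label{eq:ibp}
(\xi-\xi')p\approx i\nabla_zp,\qquad(\eta-\eta')p\approx-i\nabla_zp.
\end{equation}
Indeed, the term in which the derivative falls on $\bg(y)$ is covered by \eqref{eq:err}. Let $\kappa$ denote any component of $(\xi-\xi')/\lambda$ or of $\eta-\eta'$. Then $\kappa\,O_j\approx O_{j+1}$ and $\kappa\,q\,O_j\approx q\,O_{j+1}$.

\smallskip\noindent\textbf{The Morawetz identity.}
Let $p=O_0$ depend on $\bg$ only through $\bar g$. We integrate $\frac d{dt}\cB[p]$ over $I$. The boundary terms and the term containing $\partial_t\bar g$ are $O(\cE)$ by \eqref{eq:err}.

When $\partial_t$ falls on $u$ or $\bar u$, we substitute $\partial_tu=-i\Op(H)u+f$. The source $f$ contributes $O(\cE)$. By \eqref{eq:freeze} with $b=H/\lambda$, freezing the coefficients of $H$ at the point $x$ also costs $O(\cE)$. What remains has the symbol $-i(\xi-\xi')\cdot V(\bg(x),\xi,\xi')\,p$. After an integration by parts in $x$, it becomes $V(\bg(x),\xi,\xi')\cdot\nabla_zp$, up to $O(\cE)$. We may now replace $\bg(x)$ by $\bg(y)$, because $|\bg(x)-\bg(y)|\,r^{-1}\le W(x)+W(y)$.

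The terms in which $\partial_t$ falls on $v$ or $\bar v$ are treated in the same way, and they give $-V(\bg(y),\eta,\eta')\cdot\nabla_zp$. The shift cancels, and we conclude that
\[
N\,\mathbf w\cdot\nabla_zp\approx0,\qquad\mathbf w=\bar g^{-1}\Big(\frac{\xi+\xi'}{|\xi|_{\bar g}+|\xi'|_{\bar g}}-\frac{\eta+\eta'}{|\eta|_{\bar g}+|\eta'|_{\bar g}}\Big).
\]
We choose $p=\mathbf w\cdot\nabla_za$, where $a=(R^2+\bar g_{ij}z^iz^j)^{1/2}$. With $a_{ij}=\partial_{z^i}\partial_{z^j}a=O_1$, this gives
\begin{equation}\label{eq:id}
N\,a_{ij}\mathbf w^i\mathbf w^j\approx0.
\end{equation}

\smallskip\noindent\textbf{Positivity.}
Let $\mathbf v=\mathbf w(\Xi,\Xi)$ and $\mathbf v'=\mathbf w(\Xi',\Xi')$. The symbol $\mathbf v-q$ vanishes when $q=0$ and when $\bar g=\delta$. Hence $\mathbf v=(1+\epsilon_0O_0)q$. Since $\mathbf w$ is symmetric in $\Xi$ and $\Xi'$, Taylor's formula gives $\mathbf w=\frac12(\mathbf v+\mathbf v')+\kappa^2O_0$. Therefore
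\begin{equation}\label{eq:exp}
a_{ij}\mathbf w^i\mathbf w^j=a_{ij}\mathbf v^i\mathbf v'^j+\tfrac14a_{ij}(\mathbf v-\mathbf v')^i(\mathbf v-\mathbf v')^j+\kappa^2q\,O_1+\kappa^4O_1.
\end{equation}

The next identities are tensorial in $(\bar g,z,\Xi,\Xi')$, so we write them in a $\bar g$-orthonormal basis. Let $\Pi_\xi$ be the orthogonal projection onto $\xi^\perp$. Then
\[
\mathbf v-\mathbf v'=\frac{\Pi_\xi}{|\xi|}(\xi-\xi')-\frac{\Pi_\eta}{|\eta|}(\eta-\eta')+\kappa^2O_0.
\]
By \eqref{eq:ibp}, the second term on the right of \eqref{eq:exp} may be replaced by $-\frac14(S^{ij}\partial_{z^i}\partial_{z^j})^2a+O_4$, where
\[
S=\frac{\Pi_\xi}{|\xi|}+\frac{\Pi_\eta}{|\eta|}=\varsigma\,\Pi_\eta+q\,O_0,\qquad\varsigma=\frac1{|\xi|}+\frac1{|\eta|}\sim1.
\]
Let $\Delta_\perp$ be the Laplacian in the $d-1$ components of $z$ orthogonal to $\eta$. We have shown that
\begin{equation}\label{eq:id2}
Na_{ij}\mathbf w^i\mathbf w^j\approx Na_{ij}\mathbf v^i\mathbf v'^j-\tfrac14N\varsigma^2\Delta_\perp^2a+q\,O_3+O_4.
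\end{equation}

Put $b^2=R^2+(z\cdot\eta/|\eta|)^2$. For any exponent $\tau$,
\[
\Delta_\perp a^\tau=\tau(\tau+d-3)a^{\tau-2}-\tau(\tau-2)b^2a^{\tau-4}.
\]
It follows that
\begin{equation}\label{eq:bilap}
-\Delta_\perp^2a=\frac{(d-2)(d-4)}{a^3}+\frac{6(d-4)b^2}{a^5}+\frac{15\,b^4}{a^7}.
\end{equation}
This is where we use $d\ge4$. After expanding the powers of $b^2$, we see that $-\frac14N\varsigma^2\Delta_\perp^2a$ is a finite sum of squares of real symbols $\pi_l(\bg,z,\Xi)=O_{3/2}$. One of them is $\frac12\sqrt{15N}\,\varsigma R^2a^{-7/2}$. For each of them,
\[
\pi_l(\Xi)^2=\pi_l(\Xi)\pi_l(\Xi')+\kappa\,O_3,\qquad\cB[\pi_l(\Xi)\pi_l(\Xi')]=\iint|\pi_l(\bg(y),z,D)F|^2\ge0.
\]
Also $(a_{ij})\gtrsim R^2r^{-3}$ as a matrix. Combining \eqref{eq:low}, \eqref{eq:id} and \eqref{eq:id2}, we obtain
\[
\int_I\iint\Big(\frac{R^2}{r^3}|\mathbf v(\bg(y),D)F|^2+\frac{R^4}{r^7}|\varsigma(\bg(y),D)F|^2\Big)\les\cE+R^{-1}\cX.
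\]

Let $\varsigma_0$ be the value of $\varsigma$ for $\bar g=\delta$. Replacing $\mathbf v$ by $q$ and $\varsigma$ by $\varsigma_0$ produces the pointwise errors $O(\epsilon_0\M(qF))$ and $O(\epsilon_0\M F)$. These contribute $O(\epsilon_0^2\cX)$. Since $\varsigma_0$ is elliptic, $|F|\les\M(\varsigma_0(D)F)$, and $\M$ is also bounded on $L^2(r^{-7}dxdy)$. Taking the supremum over $R$ gives
\[
\cX\les\cE+(R_0^{-1}+\epsilon_0^2)\cX.
\]
We fix $R_0$ large and $\epsilon_0$ small, and conclude that $\cX\les\cE$.

\smallskip\noindent\textbf{The real waves.}
Since $R_0$ is now a constant, it is enough to prove \eqref{eq:mor} for $R\ge R_0$. The first term is controlled because $|\mathcal U(x)||\mathcal V(y)|\les\M F$.

For the second term we also need a bound for $G=\mathcal Ru(x)\,\overline{v(y)}-u(x)\,\overline{\mathcal Rv(y)}$, where $\mathcal R=D/|D|$. We have
\[
\iint\frac R{r^2}\big(|qF|^2-|G|^2\big)=\cB\Big[\frac R{r^2}\Big(\frac\xi{|\xi|}-\frac{\xi'}{|\xi'|}\Big)\cdot\Big(\frac\eta{|\eta|}-\frac{\eta'}{|\eta'|}\Big)\Big].
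\]
This symbol contains two factors $\kappa$, and $Rr^{-2}=O_0$. So it is $\approx R\,O_4$. By \eqref{eq:low},
\begin{equation}\label{eq:G}
\int_I\iint Rr^{-2}\big(|qF|^2+|G|^2\big)\les\cE.
\end{equation}

In $\mathcal U(x)$, replace $\bar g(x)$ by $\bar g(y)$. On $\{|z|\le R\}$ we have $|\bar g(x)-\bar g(y)|^2\les R(W(x)+W(y))$. By \eqref{eq:err}, the error therefore contributes $O(R\cE)$ to \eqref{eq:mor}. After the replacement,
\[
\mathcal U\wedge\mathcal V=\tfrac12\re\big(\mathbf n(D)u\wedge\mathbf n(D)v+\mathbf n(D)u\wedge\overline{\mathbf n(D)v}\,\big).
\]
The symbol $\mathbf n(\xi)\wedge\mathbf n(\eta)$ vanishes on $\{q=0\}$. So the two terms are bounded by $\M(qF)$ and $\M G$, respectively. Now \eqref{eq:G} finishes the proof.
\end{proof}

\section{Step 4: The bootstrap estimates}

Consider a regular solution on $I=[0,T]$, in the gauge \eqref{eq:gauge}, with the data from Step 1. We use a frequency envelope, as in \cite{Tao}:
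\[
c_\lambda=\sum_\mu\min\{(\lambda/\mu)^{1/4},(\mu/\lambda)^2\}\,\mu^s\|(U,\Gamma)_\mu(0)\|_{L^2},\qquad a_\lambda=\lambda^{-s}c_\lambda.
\]
By \eqref{eq:init} and \eqref{eq:zero},
\begin{equation}\label{eq:env}
\|c\|_{\ell^2}\les\cD,\qquad(\lambda/\nu)^2c_\lambda\le c_\nu\le(\nu/\lambda)^{1/4}c_\lambda\quad\text{for }\nu\ge\lambda.
\end{equation}

\begin{proposition}\label{prop:boot}
Let $C_0$ be large, and let $\cD$ be small in terms of $C_0$. Assume that, for all $\lambda$,
\begin{equation}\label{B1}
\|U_\lambda\|_{L^\infty L^2}+\|\Gamma_\lambda\|_{L^\infty L^2}+\lambda^{\frac12}\|\Gamma_\lambda\|_{L^2L^2}\le C_0a_\lambda,\qquad\|\vartheta\|_{L^\infty L^\infty}\le C_0\cD,
\end{equation}
and that, for all $R^{-1}\le\mu\le\lambda$,
\begin{equation}\label{B2}
\int_I\iint_{|x-y|\le R}\Big(\frac{|U_\lambda(x)|^2|U'_\mu(y)|^2}{(\mu R)^2}+|U_\lambda(x)\wedge U'_\mu(y)|^2\Big)\le C_0R\,a_\lambda^2a_\mu^2.
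\end{equation}
Then \eqref{B1} and \eqref{B2} hold with $C_0/2$ in place of $C_0$. Moreover, \eqref{eq:main} holds on $I$.
\end{proposition}

The rest of this section is devoted to the proof. Constants in $\les$ do not depend on $C_0$, while those in $\les_0$ may.

\subsection{Norms defined by the energy densities}
Let $\mathcal P$ be the family of weights
\[
p=(C_0a_\lambda)^{-2}\,\M_\sigma(|U_\lambda|^2),\qquad\sigma\le\lambda.
\]
Our substitutes for $L^qL^\infty$, $q=1,2$, and for $L^1L^2$ are
\[
\|f\|_{\cL^q}=\sup_{p\in\mathcal P}\Big(\int_I\!\int|f|^qp\Big)^{1/q},\qquad\|f\|_{\cN}=\sup_{p\in\mathcal P}\int_I\!\int|f|\sqrt p.
\]
These norms are monotone in $|f|$, and $\|f\|_{\cL^q}\les\|f\|_{L^qL^\infty}$ by \eqref{B1}. For each $p\in\mathcal P$ and each $\rho$, there is $p'\in\mathcal P$ with $\M_\rho p\les p'$ and $\M_\rho\sqrt p\les\sqrt{p'}$. Hence $\M_\rho$ is bounded in all three norms, uniformly in $\rho$. So is every smooth multiplier of order zero localized at frequency $\rho$.

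For all $\rho$ and $\lambda$, we have $|U_\lambda|\les\M_\lambda U_\lambda$, and $\M_\rho U_\lambda\les_0a_\lambda\sqrt p$ for some $p\in\mathcal P$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:hol}
\begin{aligned}
\|f\,\M_\rho U_\lambda\|_{L^2L^2}&\les_0a_\lambda\|f\|_{\cL^2},&\qquad\|f\,\M_\rho U_\lambda\|_{\cN}&\les_0a_\lambda\|f\|_{\cL^1},\\
\|ff'\|_{\cL^1}&\le\|f\|_{\cL^2}\|f'\|_{\cL^2},&\|ff'\|_{\cN}&\le\|f\|_{L^2L^2}\|f'\|_{\cL^2}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:sub}
We have $\|U_\mu\|_{\cL^2}\les_0\mu^{1/2}c_\mu$. If $\rho\le\mu\le\nu$ and $\mu\sim\nu$, then
\begin{equation}\label{eq:hh}
\rho^{-1}\|\M_\rho(U_\mu\wedge U'_\nu)\|_{\cL^1}\les_0(\rho/\nu)^{d-3}c_\mu c_\nu.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma\le\min(\lambda,\mu)$. Summing \eqref{B2} over dyadic $R\ge\sigma^{-1}$ gives
\begin{align}
\iiint\chi_\sigma(x-y)\,|U''_\lambda(x)|^2|U_\mu(y)|^2&\les_0\sigma^{d-3}\mu^2a_\lambda^2a_\mu^2,\label{eq:s1}\\
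\iiint\chi_\sigma(x-y)\,|U''_\lambda(x)\wedge U_\mu(y)|^2&\les_0\sigma^{d-1}a_\lambda^2a_\mu^2.\label{eq:s2}
\end{align}
Since $|U_\mu|^2\les\M_\mu(|U_\mu|^2)$, it suffices to test $|U_\mu|^2$ against weights with $\sigma\le\mu$. Then \eqref{eq:s1} gives $\|U_\mu\|^2_{\cL^2}\les_0\mu^{d-1}a_\mu^2=\mu c_\mu^2$.

Similarly, for \eqref{eq:hh} it suffices to test $|U_\mu\wedge U'_\nu|$ against weights with $\sigma\le\rho$. The triangle inequality for the sines of the angles between three lines shows that
\[
|U''_\lambda(x)|\,|U_\mu(y)\wedge U'_\nu(y)|\le|U''_\lambda(x)\wedge U_\mu(y)|\,|U'_\nu(y)|+|U''_\lambda(x)\wedge U'_\nu(y)|\,|U_\mu(y)|.
\]
Multiply by $\chi_\sigma(x-y)|U''_\lambda(x)|$, integrate, and apply the Cauchy--Schwarz inequality with \eqref{eq:s1} and \eqref{eq:s2}. The result is
\[
\les_0\sigma^{d-2}\nu\,a_\lambda^2a_\mu a_\nu\les\rho^{d-2}\nu^{3-d}a_\lambda^2c_\mu c_\nu.\qedhere
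\]
\end{proof}

\subsection{Closing the estimates for $\omega$ and $\theta$}
Set
\[
[f]^0_\lambda=\lambda^s\|f_\lambda\|_{L^\infty L^2}+\lambda^{s+\frac12}\|f_\lambda\|_{L^2L^2},\qquad[f]_\lambda=[f]^0_\lambda+\|f_\lambda\|_{\cL^1},
\]
\[
\|f\|_{\cG_0}=\sup_\lambda c_\lambda^{-1}[f]^0_\lambda,\qquad\|f\|_{\cG}=\sup_\lambda c_\lambda^{-1}[f]_\lambda+\cD^{-1}\sum_\lambda[f]_\lambda.
\]
Thus $\|\Gamma\|_{\cG_0}\le C_0$. If $\|f\|_{\cG_0}\le1$, Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\|f_\mu\|_{L^\infty L^\infty}\les\mu c_\mu,\qquad\|f_\mu\|_{L^2L^\infty}\les\mu^{1/2}c_\mu.
\end{equation}
Likewise $\|U_\mu\|_{L^\infty L^\infty}\les_0\mu c_\mu$.

\begin{lemma}\label{lem:prod}
The following bounds hold.
\begin{itemize}
\item[(a)] $\||D|^{-1}(ff')\|_{\cG}\les_0\cD\|f\|_{\cG_0}\|f'\|_{\cG_0}$ and $\||D|^{-1}(U\wedge U')\|_{\cG}\les_0\cD$.
\item[(b)] For $\varphi=\Phi(\theta)-\Phi(dx)$ and $j=0,1$, we have $\||D|^{-j}(\varphi\,|D|^jf)\|_{\cG}\les_0\cD\|f\|_{\cG}$.
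\end{itemize}
\end{lemma}

\begin{proof}
(a) Normalize $\|f\|_{\cG_0}=\|f'\|_{\cG_0}=1$. Let $\mu\le\nu$, and let $Q$ be $f_\mu f'_\nu$ or $U_\mu\wedge U'_\nu$. Then $Q_\lambda=0$ unless $\lambda\sim\nu$ or $\lambda\le\mu\sim\nu$. We claim that
\begin{equation}\label{eq:piece}
\lambda^{-1}[Q]_\lambda\les_0(\mu/\nu)^{1/2}(\lambda/\nu)^{1/2}c_\mu c_\nu.
\end{equation}
By \eqref{eq:env}, the sum of the right hand side over $\mu$ and $\nu\gtrsim\lambda$ is $O(\cD c_\lambda)$. Its sum over $\lambda$ as well is $O(\cD^2)$. So \eqref{eq:piece} implies (a). We check the three norms in turn.

By Bernstein's inequality, $\|Q_\lambda\|_{L^\infty L^2}\les_0\min(\lambda,\mu)^{d/2}a_\mu a_\nu$. This gives \eqref{eq:piece} with the factor $(\mu/\nu)(\lambda/\nu)^{2s}$.

Next, $\|Q\|_{L^2L^2}\les_0\mu^{1/2}c_\mu a_\nu$. This follows from \eqref{eq:bern} for $f_\mu f'_\nu$, and from \eqref{eq:hol} and Lemma \ref{lem:sub} for $U_\mu\wedge U'_\nu$. It gives the factor $(\mu/\nu)^{1/2}(\lambda/\nu)^{s-1/2}$, which suffices because $s\ge1$.

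Finally, $\|Q\|_{\cL^1}\les_0(\mu\nu)^{1/2}c_\mu c_\nu$, which suffices if $\lambda\sim\nu$. Suppose that $\lambda\le\mu\sim\nu$. For $Q=f_\mu f'_\nu$, the bound $\|Q_\lambda\|_{L^1L^\infty}\les\lambda^d\|f_\mu\|_{L^2L^2}\|f'_\nu\|_{L^2L^2}$ gives the factor $(\lambda/\nu)^{d-1}$. For $Q=U_\mu\wedge U'_\nu$, estimate \eqref{eq:hh} gives the factor $(\lambda/\nu)^{d-3}$.

(b) We have $|\varphi|\les_0\cD$. By telescoping, $\varphi=\sum_\mu\vartheta_\mu m_\mu$, where
\[
m_\mu=\int_0^1\Phi'(dx+\vartheta_{<\mu}+\tau\vartheta_\mu)\,d\tau,\qquad|\nabla^lm_\mu|\les_l\mu^l.
\]
So $\|P_\lambda(\vartheta_\mu m_\mu)\|_{L^2}\les\min(1,\mu/\lambda)^{10d}\|\vartheta_\mu\|_{L^2}$ at each time. With \eqref{eq:env}, this yields $\|\nabla\varphi\|_{\cG_0}\les_01$.

The term $\varphi_{<\nu/8}|D|^jf_\nu$ has frequency $\sim\nu$, and we estimate it using $|\varphi_{<\nu/8}|\les_0\cD$. The remaining terms are $\varphi_\mu|D|^jf_\nu$ with $\nu\les\mu$, and their output frequency satisfies $\lambda\les\mu$. For these, $\lambda^{-j}\nu^j\mu^{-1}\les\lambda^{-1}$. So they are bounded by \eqref{eq:piece}, applied to the pieces $\mu\varphi_\mu$ and $\nu^{-j}|D|^jf_\nu$.
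\end{proof}

By \eqref{eq:free} and \eqref{eq:init}, $\|\Gamma^\circ\|_{\cG}\les1$. Apply Lemma \ref{lem:prod} to \eqref{eq:om}, using \eqref{eq:wedge}. This gives $\|\omega-\omega^\circ\|_{\cG}\les_0\cD$. Then \eqref{eq:th} and part (b) with $j=0$ give $\|\nabla\theta\|_{\cG}\les1+\|\omega\|_{\cG}$. Thus, for small $\cD$,
\begin{equation}\label{eq:Gam}
\|\Gamma\|_{\cG}+\|\Phi(\theta)\Gamma\|_{\cG}\les1,\qquad\|\omega\|_{L^\infty\dot B^s}+\|\vartheta\|_{L^\infty\dot B^{s+1}}\les\cD.
\end{equation}
This improves the bounds on $\Gamma$ and $\vartheta$ in \eqref{B1}.

We now define
\[
W=C\sum_\rho\M_\rho\Gamma_\rho.
\]
For a suitable constant $C$, this function satisfies \eqref{eq:W}. The first condition follows from \eqref{eq:dg}. For the second, it is enough to note that
\[
|\vartheta_\rho(x)-\vartheta_\rho(y)|\les|x-y|\,\big(\M_\rho\Gamma_\rho(x)+\M_\rho\Gamma_\rho(y)\big).
\]
When $|x-y|\le\rho^{-1}$, this follows from $|\nabla\vartheta_\rho|\les\M_\rho\Gamma_\rho$. Otherwise it follows from $\rho|\vartheta_\rho|\les\M_\rho\Gamma_\rho$. By \eqref{eq:Gam},
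\begin{equation}\label{eq:W1}
\|W\|_{\cL^1}\les\cD.
\end{equation}

\subsection{Closing the estimates for $k$}
We measure source terms in the norm
\[
\|f\|_{\cN_\lambda}=\|f\|_{\cN}+\lambda^{-\frac12}\|f\|_{L^2L^2}+\lambda^{-1}\|f\|_{L^\infty L^2}.
\]
The symbol $\mathrm{Err}_\lambda$ denotes any function with $\|\mathrm{Err}_\lambda\|_{\cN_\lambda}\les_0\cD a_\lambda$.

For all $\lambda$ and $\mu$, we have
\begin{equation}\label{eq:WU}
\|W\,\M_\lambda U_\mu\|_{\cN_\lambda}+\|\M_\lambda(WU_\mu)\|_{\cN_\lambda}\les_0\cD a_\mu.
\end{equation}
The $\cN$ bound follows from \eqref{eq:hol} and \eqref{eq:W1}. At a fixed time, the $\rho$-th term of $W$ contributes at most $\min(\rho,\lambda)^{d/2}\|\Gamma_\rho\|_{L^2}\|U_\mu\|_{L^2}$ to the $L^2$ norm of either function. Summing over $\rho$ gives the other two bounds.

Write the evolution equations in \eqref{eq:U} as $\partial_tU=i\Op(\mathbf A)U+\mathcal Z$, where $\mathbf A(\bg,\xi)$ is linear in $\xi$.

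\begin{lemma}\label{lem:para}
We have $\partial_tU_\lambda=i\Op(\mathbf A)U_\lambda+\mathrm{Err}_\lambda$ and $\partial_iU^j_\lambda-\partial_jU^i_\lambda=\mathrm{Err}_\lambda$.
\end{lemma}

\begin{proof}
We must sum the terms $P_\lambda(\Phi(\theta)\Gamma U_\mu)$ and $[P_\lambda,\Phi(\theta)]\nabla U_\mu$ over $\mu$.

Let $\mu\ge\lambda/8$. If $K_\lambda$ is the kernel of $P_\lambda$, the commutator equals
\[
\int K_\lambda(x-x')\big(\Phi(\theta(x'))-\Phi(\theta(x))\big)\nabla U_\mu(x')\,dx'.
\]
Integrate by parts, and use the bounds for $\nabla\theta$ and for the increments of $\theta$ proved above. Both terms are then bounded by $W\,\M_\lambda U_\mu+\M_\lambda(WU_\mu)$. Now apply \eqref{eq:WU}, and note that $\sum_{\mu\gtrsim\lambda}a_\mu\les a_\lambda$.

Let $\mu<\lambda/8$. Then only the frequencies $\nu\sim\lambda$ of the coefficients contribute. Both terms are bounded by sums of $\M_\lambda(\M_\nu f_\nu\cdot\M_\mu U_\mu)$, where $f$ has the form $\Phi(\theta)\Gamma$. By \eqref{eq:hol}, Lemma \ref{lem:sub} and \eqref{eq:Gam}, the $\cN$ norm of this is $\les_0(\mu/\lambda)^{1/2}c_\mu a_\lambda$. The other two parts of the $\cN_\lambda$ norm are $\les_0(\mu/\lambda)c_\mu a_\lambda$, since $|U_\mu|\les_0\mu c_\mu$. These bounds can be summed over $\mu$.
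\end{proof}

We diagonalize the system using the row vector $\ell=(1,-\bar g^{-1}\xi/|\xi|_{\bar g})$. It satisfies $\ell\mathbf A=-H\ell$, and it depends on $\bg$ only through $\bar g$. Define
\[
u^\lambda=\tilde P_\lambda\Op(\ell)U_\lambda.
\]
This is a wave of frequency $\lambda$, and $\M_\lambda u^\lambda\les\M_\lambda U_\lambda$. The commutator $[\partial_t,\Op(\ell)]U_\lambda$ is $O(W\,\M_\lambda U_\lambda)$. Compositions of operators are governed by \eqref{eq:freeze} and \eqref{eq:WU}. So Lemma \ref{lem:para} gives
\[
(\partial_t+i\Op(H))u^\lambda=\mathrm{Err}_\lambda,\qquad\Op(\mathbf n)u^\lambda=\Op(\mathbf n\ell)U_\lambda+\lambda^{-1}\mathrm{Err}_\lambda.
\]
From the first identity and \eqref{eq:W1}, we get
\begin{equation}\label{eq:E}
\cE[u^\lambda]\le\big(C+C(C_0)\cD\big)a_\lambda^2\les a_\lambda^2.
\end{equation}

Since $U_\lambda$ is real, the real part of $\Op(\mathbf n\ell)U_\lambda$ is given by the part of $\mathbf n\ell$ which is even in $\xi$. That part fixes $U^0$, and it sends $U^i$ to
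\[
\frac{\xi_i\,\bar g^{jl}\xi_l}{|\xi|^2_{\bar g}}U^j=U^i+\frac{\bar g^{jl}\xi_l}{|\xi|_{\bar g}^2}\big(\xi_iU^j-\xi_jU^i\big).
\]
The curl equation in Lemma \ref{lem:para} now shows that
\begin{equation}\label{eq:rec}
U_\lambda=\re\Op(\mathbf n)u^\lambda+\lambda^{-1}\mathrm{Err}_\lambda.
\end{equation}

\subsection{Completing the proof of Proposition \ref{prop:boot}}
By Proposition \ref{prop:mor}, \eqref{eq:E} and \eqref{eq:rec}, we have $\|U_\lambda\|_{L^\infty L^2}\les a_\lambda$. This completes the improvement of \eqref{B1}.

Insert \eqref{eq:rec} for both factors in \eqref{B2}. By \eqref{eq:mor}, the main term is $\les Ra_\lambda^2a_\mu^2$. In the other terms, we bound the integrand by the product of the squared moduli and drop the restriction $|x-y|\le R$. We place an error factor in $L^2L^2$ and the other factor in $L^\infty L^2$. These terms are then
\[
\les_0\cD^2(\lambda^{-1}+\mu^{-1})a_\lambda^2a_\mu^2\les\cD^2R\,a_\lambda^2a_\mu^2.
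\]
So \eqref{B2} holds with $C_0/2$, if $C_0$ is chosen large and then $\cD$ small.

The fixed time bounds in \eqref{eq:main} follow from \eqref{B1}, \eqref{eq:env}, \eqref{eq:Gam} and \eqref{A1}. Finally, \eqref{eq:hol} and Lemma \ref{lem:sub} give
\[
\|U_\lambda\|_{L^4L^4}\les_0\lambda^{1-\frac{d+1}4}c_\lambda,\qquad\|U_\lambda\|_{L^\infty L^\infty}\les_0\lambda c_\lambda.
\]
Since $4<d+1<\infty$, real interpolation bounds $U=\sum_\lambda U_\lambda$ in the Lorentz space $L^{d+1,2}\subset L^{d+1}$ by a multiple of $\|c\|_{\ell^2}$. \qed

\section{The final step: Persistence of regularity}\label{sec:pers}

Fix $C_0$. Steps 1 and 2 give a regular solution near $t=0$. Extend it to a maximal interval $[0,T_*)$ on which it is regular and satisfies \eqref{eq:gauge}.

The best constants in \eqref{B1} and \eqref{B2} depend continuously on $T<T_*$, as long as $\vartheta$ is small. Indeed, $U$ and $\Gamma$ are smooth in time with values in $H^\infty$, while $a_\lambda\ge c(1+\lambda)^{-s-2}$ for some $c>0$ depending on the data. Also, the time integrand in \eqref{B2} is at most $2R\mu\|U_\lambda\|^2_{L^2}\|U'_\mu\|_{L^2}^2$. At $T=0$, both conditions hold with $C_0/2$. By Proposition \ref{prop:boot}, the bounds \eqref{B1} and \eqref{eq:main} therefore hold on all of $[0,T_*)$.

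Suppose that $T_*<\infty$. From here on, constants may depend on the data, on $T_*$ and on $j$. Since the data are smooth, $c_\lambda\les\min(1,\lambda^{-2})$. So \eqref{B1} shows that $U$ and $\Gamma$ are bounded on $[0,T_*)\times\R^d$.

We first bound $\Gamma$ in terms of $U$. We have $\||D|^{-1}(ff')\|_{L^2}\les\|f\|_{L^d}\|f'\|_{L^2}$, and $\omega$ is small in $L^d$. So \eqref{eq:om} and \eqref{eq:th} give $\|\Gamma\|_{L^2}\les1+\|U\|_{L^2}$. For $j\ge1$, the same equations and the Moser estimates give
\[
\|\nabla\omega\|_{H^{j-1}}\les1+\|\Gamma\|_{H^{j-1}}+\|U\|_{H^{j-1}},\qquad\|\nabla\theta\|_{H^j}\les1+\|\omega\|_{H^j}+\|\Gamma\|_{H^{j-1}}.
\]
By induction, $\|\Gamma\|_{H^j}\les1+\|U\|_{H^j}$.

The evolution system in \eqref{eq:U} is symmetrized by $\operatorname{diag}(1,\bar g^{-1})$. By \eqref{eq:dg}, the first derivatives of this matrix are bounded. The classical energy estimate gives
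\[
\|U(t)\|_{H^j}\les1+\int_0^t\big(\|U\|_{H^j}+\|\Gamma\|_{H^j}\big)dt'.
\]
By Gr\"onwall's inequality, $U$ and $\Gamma$ are bounded in every $H^j$ up to $T_*$. By \eqref{eq:ode}, $(Y-Y_0,e-1)$ then converges in $\cH\times H^\infty$ as $t\to T_*$. By \eqref{eq:main}, the limit is a small slice at time $T_*$.

The last paragraph of the proof of Proposition \ref{prop:loc} shows that all time derivatives converge as well. Their limits agree with those of the local solution issued from this slice. The two solutions therefore join to form a regular solution beyond $T_*$, which is a contradiction. Hence $T_*=\infty$, and Theorem \ref{thm:main} is proved. \qed

\appendix
\section{Functional inequalities on $\R^d$}

We use the standard Moser and interpolation estimates freely; see \cite{BCD}.

\begin{lemma}
Let $X$ be $\dot H^\tau$ or $\dot B^\tau$, with $|\tau|<d/2$. Then
\begin{align}
\|ff'\|_X&\les\big(\|f\|_{L^\infty}+\|f\|_{\dot H^{d/2}}\big)\|f'\|_X,\label{A1}\\
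\|ff'\|_{\dot B^{s-1}}&\les\|f\|_{\dot H^s}\|f'\|_{\dot H^s},\label{A2}\\
\textstyle\sum_\lambda\lambda^s\|[P_\lambda,f]f'\|_{L^2}&\les\|\nabla f\|_{\dot H^s}\|f'\|_{\dot H^s}.\label{A3}
\end{align}
Moreover, suppose that $0<\tau<d$ and $\|\nabla^jf^\lambda\|_{L^2}\le\lambda^{j-\tau}\gamma_\lambda$ for $j=0$ and $j=d$. Then
\begin{equation}\label{A4}
\textstyle\|\sum_\lambda f^\lambda\|_{\dot H^\tau}\les\|\gamma\|_{\ell^2},\qquad\|\sum_\lambda f^\lambda\|_{\dot B^\tau}\les\|\gamma\|_{\ell^1}.
\end{equation}
\end{lemma}

\begin{proof}
The function $P_\lambda(f_\mu f'_\nu)$ vanishes unless the two largest of $\lambda,\mu,\nu$ are comparable. Its $L^2$ norm is $\les\min(\lambda,\mu,\nu)^{d/2}\|f_\mu\|_{L^2}\|f'_\nu\|_{L^2}$. Summing gives \eqref{A2}. It also gives \eqref{A1}, if the terms $f_{<\nu/8}f'_\nu$ are estimated by means of $\|f\|_{L^\infty}$.

In \eqref{A3}, the commutator with $f_\mu$ gains a factor $\mu/\lambda$ when $\mu\ll\lambda$. When $\mu\gtrsim\lambda$, we estimate its two terms separately by Bernstein's inequality. In each case there is geometric decay away from the diagonal, and the Cauchy--Schwarz inequality applies.

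Finally, \eqref{A4} follows from the bound $\mu^\tau\|P_\mu f^\lambda\|_{L^2}\les\min\{(\mu/\lambda)^\tau,(\lambda/\mu)^{d-\tau}\}\gamma_\lambda$.
\end{proof}

\begin{lemma}\label{lem:ell}
Let $M^{-1}\delta\le\bar g\le M\delta$, and let $\|\nabla\bar g\|_{\dot H^s}$ be small in terms of $M$. Then every two-tensor $T\in H^\infty$ satisfies
\[
\|T\|_{\dot B^s}\les\|\partial_lT_{ij}-\partial_iT_{lj}\|_{\dot B^{s-1}}+\|T_{ij}-T_{ji}\|_{\dot B^s}+\|\bar g^{ij}T_{ij}\|_{\dot B^s}.
\]
\end{lemma}

\begin{proof}
Call the right hand side $K$. On the Fourier side, its first term controls the components of $\hat T(\xi)$ whose first slot is orthogonal to $\xi$. Its second term then controls those whose second slot is orthogonal to $\xi$. Hence $T=\nabla^2f+T'$ for a scalar $f$, with $\|T'\|_{\dot B^s}\les K$. By \eqref{A1} and \eqref{A3},
\[
\sum_\lambda\lambda^s\|\bar g^{ij}\partial_i\partial_jf_\lambda\|_{L^2}\les K+\|\nabla\bar g\|_{\dot H^s}\|\nabla^2f\|_{\dot H^s}.
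\]
Pair $\bar g^{ij}\partial_i\partial_jf_\lambda$ with $f_\lambda$ and integrate by parts. Since $\nabla\bar g$ is small in $L^d$, we obtain $\lambda^2\|f_\lambda\|_{L^2}\les\|\bar g^{ij}\partial_i\partial_jf_\lambda\|_{L^2}$. The last term in the display can therefore be absorbed, and $\|\nabla^2f\|_{\dot B^s}\les K$.
\end{proof}

\end{document}
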